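\documentclass[reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb,mathrsfs}

\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\abs}[1]{|#1|}
\newcommand{\Norm}[2]{\|#1\|_{#2}}
\newcommand{\BNorm}[2]{\Big\|#1\Big\|_{#2}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\ave}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\Car}{\mathfrak{C}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\title[The separated bump conjecture]{The separated bump conjecture and two-weight, vector-valued wavelet expansions}
\author{Claude}
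\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the separated bump conjecture for Calder\'on--Zygmund operators, and its weak-type form, for every \(p\in(1,\infty)\) and for functions with values in any UMD space. The result holds for all rearrangement invariant bumps with a bounded associate maximal operator, and for entropy bumps. It also holds for a scale of weaker conditions, depending on a parameter \(\tau<1\), and fails at \(\tau=1\). Unconditional convergence of wavelet expansions between two weighted Bochner spaces is a consequence.
\end{abstract}

\maketitle

\section{Introduction}

Two weights \(w\) and \(\sigma\) on \(\R^d\) (non-negative, locally integrable functions), an exponent \(p\in(1,\infty)\), and a Banach space \(X\) give rise to the inequalities
\begin{align}
  \Norm{T(f\sigma)}{L^p(w;X)} &\leq C\Norm{f}{L^p(\sigma;X)},\label{eq:strong}\\
  \Norm{T(f\sigma)}{L^{p,\infty}(w;X)} &\leq C\Norm{f}{L^p(\sigma;X)}\label{eq:weak}
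\end{align}
for compactly supported \(f\). Throughout the paper, \(X\) is a UMD space and \(T\) is a Calder\'on--Zygmund operator, that is, a bounded operator on \(L^2(\R^d)\) with a standard kernel. The letter \(Q\) denotes a cube with sides parallel to the axes, \(\sigma(Q):=\int_Q\sigma\), and \(\ave{\sigma}_Q:=\sigma(Q)/\abs{Q}\).

Hyt\"onen, Salinas and Viviani \cite{HSV} used the case \(w=\sigma^{1-p}\in A_p\) of \eqref{eq:strong} to obtain wavelet expansions in weighted Bochner spaces, and from these their Carleson estimates for weighted BMO functions. When the two weights are unrelated, the boundedness of the Muckenhoupt quantities
\begin{equation*}
  \alpha_Q:=\ave{w}_Q\ave{\sigma}_Q^{p-1}
\end{equation*}
no longer implies \eqref{eq:strong}. It is an old problem to decide how much this condition has to be strengthened; see \cite{CMP}.

A Young function is a convex, strictly increasing \(B:[0,\infty)\to[0,\infty)\) with \(B(0)=0\) and \(B(t)/t\to\infty\). It defines the averages
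\begin{equation*}
  \Norm{f}{B,Q}:=\inf\{\lambda>0:\ave{B(\abs{f}/\lambda)}_Q\leq 1\}.
\end{equation*}
Its complementary function \(\bar B\) belongs to the class \(B_p\) if \(\int_1^{\infty}\bar B(t)t^{-p-1}\ud t<\infty\). Consider the two ``bump'' conditions
\begin{align}
  \sup_Q\,\ave{w}_Q^{1/p}\Norm{\sigma^{1/p'}}{B,Q} &<\infty,\label{eq:bumpB}\\
  \sup_Q\,\Norm{w^{1/p}}{A,Q}\ave{\sigma}_Q^{1/p'} &<\infty.\label{eq:bumpA}
\end{align}
P\'erez \cite{Perez} proved that \eqref{eq:bumpB} with \(\bar B\in B_p\) gives the analogue of \eqref{eq:strong} for the Hardy--Littlewood maximal operator \(M\). For singular integrals, Lerner \cite{Lerner13} and, for \(p=2\), Nazarov, Reznikov, Treil and Volberg \cite{NRTV} proved \eqref{eq:strong} when \(\bar A\in B_{p'}\), \(\bar B\in B_p\), and both Orlicz averages appear in the same supremum. The \emph{separated bump conjecture} of Cruz-Uribe, Reznikov and Volberg \cite{CRV} asserts that \eqref{eq:bumpB} and \eqref{eq:bumpA} are already enough. Its weak-type form goes back to Cruz-Uribe and P\'erez; see \cite{CP,CMP}. We prove both.

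\begin{theorem}\label{thm:Orlicz}
Let \(p\in(1,\infty)\), \(\bar A\in B_{p'}\) and \(\bar B\in B_p\). Then \eqref{eq:bumpA} implies \eqref{eq:weak}, and \eqref{eq:bumpB} together with \eqref{eq:bumpA} implies \eqref{eq:strong}.

If \(\bar A\notin B_{p'}\) or \(\bar B\notin B_p\), then there are weights on \(\R\) which satisfy \eqref{eq:bumpB} and \eqref{eq:bumpA}, but not \eqref{eq:strong} for the scalar Hilbert transform.
\end{theorem}

Much less than an Orlicz bump is actually needed. Call a Borel function \(a:(0,\infty)\to[0,\infty)\) a \emph{gauge} if
\begin{equation*}
  \|a\|:=\sum_{j\in\Z}\ \sup_{2^j\leq t<2^{j+1}}a(t)<\infty.
\end{equation*}
For \(\tau\in(0,1]\), let \([w,\sigma]_{p,\tau}\) be the infimum of \(\|a\|\) over the gauges such that
\begin{equation}\label{eq:scale}
  \ave{w}_Q\ave{\sigma}_Q^{p-1}
  \leq\Big(\frac{1}{\sigma(Q)}\int_Q a\Big(\frac{\sigma(x)}{\ave{\sigma}_Q}\Big)^{\tau}\sigma(x)\ud x\Big)^{1/\tau}
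\end{equation}
whenever \(\sigma(Q)>0\). This condition becomes weaker as \(\tau\) increases. It can be verified on a fixed fraction of the mass of \(\sigma\) in \(Q\), however concentrated the rest may be.

\begin{theorem}\label{thm:scale}
Let \(\tau\in(0,1)\). Then \eqref{eq:weak} holds with \(C\lesssim[\sigma,w]_{p',\tau}^{1/p'}\), and \eqref{eq:strong} holds with
\begin{equation*}
  C\lesssim[w,\sigma]_{p,\tau}^{1/p}+[\sigma,w]_{p',\tau}^{1/p'}.
\end{equation*}
For \(\tau=1\), the finiteness of the right side does not imply \eqref{eq:strong} for the scalar Hilbert transform.
\end{theorem}

The condition with \(\tau=1\) is still sufficient for \(M\). Thus the scale leads from the separated bump conjecture up to the Muckenhoupt--Wheeden conjecture, that two-weight bounds for \(M\) control \(T\), which is known to be false \cite{RS,RT}.

The scale also contains the entropy bumps of Treil and Volberg \cite{TV}, which are defined in terms of \(\rho_{\sigma}(Q):=\sigma(Q)^{-1}\int_Q M(1_Q\sigma)\).

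\begin{corollary}\label{cor:entropy}
Let \(\varepsilon\) be positive and non-decreasing with \(\int_1^{\infty}\frac{\ud t}{t\varepsilon(t)}<\infty\). Suppose that
\begin{equation*}
  \ave{w}_Q\ave{\sigma}_Q^{p-1}\rho_{\sigma}(Q)\varepsilon(\rho_{\sigma}(Q))
  \qquad\text{and}\qquad
  \ave{\sigma}_Q\ave{w}_Q^{p'-1}\rho_{w}(Q)\varepsilon(\rho_{w}(Q))
\end{equation*}
are bounded over the cubes with \(w(Q)\sigma(Q)>0\). Then \eqref{eq:strong} holds. The boundedness of the second quantity alone implies \eqref{eq:weak}.
\end{corollary}

In another direction, the Orlicz norms may be replaced by general ones. Let \(Y\) be a rearrangement invariant Banach function space on \((0,1)\) in the sense of \cite{BS}, with associate space \(Y'\). Put \(\Norm{f}{Y,Q}:=\Norm{f_Q^*}{Y}\), where \(f^*_Q\) is the decreasing rearrangement of \(f\) on the probability space \((Q,\mathrm{d}x/\abs{Q})\), and let \(M_Y f(x):=\sup_{Q\ni x}\Norm{f}{Y,Q}\).

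\begin{theorem}\label{thm:ri}
Let \(Y\) and \(Z\) be two such spaces, with \(M_{Y'}\) bounded on \(L^p(\R^d)\) and \(M_{Z'}\) bounded on \(L^{p'}(\R^d)\). Set
\begin{equation*}\begin{split}
  N_Y&:=\Norm{M_{Y'}}{L^p\to L^p}\,\sup_Q\,\ave{w}_Q^{1/p}\Norm{\sigma^{1/p'}}{Y,Q},\\
  N_Z&:=\Norm{M_{Z'}}{L^{p'}\to L^{p'}}\,\sup_Q\,\Norm{w^{1/p}}{Z,Q}\ave{\sigma}_Q^{1/p'}.
\end{split}\end{equation*}
Then \eqref{eq:weak} holds with \(C\lesssim N_Z\), and \eqref{eq:strong} holds with \(C\lesssim N_Y+N_Z\).
\end{theorem}

The implicit constants in these theorems depend only on \(d\), \(p\), \(X\), the Calder\'on--Zygmund constants of \(T\), and \(\tau\) where it appears.

For wavelets, we get the following two-weight counterpart of the expansions in \cite[Section~3]{HSV}. As there, \(\psi_J(x):=\abs{J}^{-1/2}\psi((x-\inf J)/\abs{J})\) for the standard dyadic intervals \(J\).

\begin{corollary}\label{cor:wavelet}
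Let \(\psi\) be a real orthonormal wavelet on \(\R\) with
\begin{equation*}
  \abs{\psi(x)}\lesssim(1+\abs{x})^{-2-\delta},\qquad\abs{\psi'(x)}\lesssim(1+\abs{x})^{-1-\delta}
\end{equation*}
for some \(\delta>0\). Let \(\sigma>0\) and \(w\not\equiv0\) satisfy any one of the above sufficient conditions for \eqref{eq:strong}. Then, for every \(g\in L^p(\sigma^{1-p};X)\), the series \(\sum_J\pair{\psi_J}{g}\psi_J\) converges unconditionally to \(g\) in \(L^p(w;X)\).
\end{corollary}

Several cases of Theorem~\ref{thm:Orlicz} were known for \(X=\mathbb{C}\). Logarithmic bumps were treated in \cite{CP,CRV}. Lacey \cite{Lacey}, Li \cite{Li} and Lerner \cite{Lerner22} obtained more general results, still under assumptions stronger than the conjectured ones. The case \(p=2\) of the conjecture is the subject of a recent preprint of Zhou \cite{Zhou}. We claim no novelty for that case; the proof below does not use \cite{Zhou}, and we have not compared the two arguments. The conclusion of Corollary~\ref{cor:entropy} was obtained in \cite{TV} for \(p=2\), and by Lacey and Spencer \cite{LS} for all \(p\), under the stronger assumption that the integral converges with \(\varepsilon^{1/p}\), respectively \(\varepsilon^{1/p'}\), in place of \(\varepsilon\).

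To our knowledge, the positive part of Theorem~\ref{thm:Orlicz} is new for every \(p\neq2\), and Theorems~\ref{thm:scale} and~\ref{thm:ri} are new for all \(p\), already for scalar functions. The negative part of Theorem~\ref{thm:Orlicz} is a standard example, and that of Theorem~\ref{thm:scale} rests on the weights of Reguera and Thiele \cite{RT}.

The proof starts from the familiar sorting of a sparse family by the averages of \(\sigma\) and by generations, as in \cite{DLR,HL}. The difficulty comes from long chains of cubes on which \(\ave{\sigma}_Q\) is almost constant while \(\alpha_Q\) grows. The main point is that a bump condition allows such growth only if the distribution of \(\sigma\) changes along the chain, and that the total amount of change is bounded. The use of convex functionals of the distribution of a weight goes back to \cite{NRTV,TV}.

Section~\ref{sec:prelim} recalls the reduction to a Carleson-type norm, and Sections~\ref{sec:levels} and~\ref{sec:main} contain the main estimate for this norm. The positive results are deduced in Section~\ref{sec:bumps}, and the negative ones are proved in Section~\ref{sec:sharp}.

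\section{Preliminaries}\label{sec:prelim}

\subsection*{Sparse domination}
A family \(\sS\) of cubes from one dyadic system is \(\eta\)-sparse if its members \(Q\) contain pairwise disjoint sets of measure at least \(\eta\abs{Q}\). Write \(A_{\sS}f:=\sum_{Q\in\sS}\ave{f}_Q1_Q\).

Since \(X\) is UMD, \(T\) is bounded on \(L^2(\R^d;X)\) by Figiel's theorem \cite{Figiel}. The sparse domination theorem then gives, for each compactly supported \(g\in L^1(\R^d;X)\), families \(\sS_1,\ldots,\sS_{3^d}\), each \(\eta\)-sparse in some dyadic system with \(\eta=\eta(d)\), such that
\begin{equation*}
  \Norm{Tg(x)}{X}\lesssim\sum_{i=1}^{3^d}A_{\sS_i}(\Norm{g}{X})(x)\qquad\text{for a.e. }x.
\end{equation*}
See \cite{CR,LN} for scalar functions, and \cite{Lorist} or \cite[Chapter~11]{HNVW} for vector-valued ones.

By monotone convergence, it suffices to estimate \(A_{\sS}\) for finite families. From now on, \emph{sparse} means that \(\sS\) is finite and that, for each \(Q\in\sS\), the members of \(\sS\) strictly inside \(Q\) cover at most half of \(Q\). A finite \(\eta\)-sparse family splits into \(n=\lceil2/\eta\rceil\) sparse ones, according to the number of ancestors modulo \(n\). Indeed, the measures of the successive generations below \(Q\) decrease and have sum at most \(\abs{Q}/\eta\).

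\subsection*{Testing conditions}
Define the Carleson-type norm
\begin{equation*}
  \Car_p(w,\sigma):=\sup_{\sS,R}\frac{1}{\sigma(R)}\int_R\Big(\sum_{Q\in\sS,\ Q\subseteq R}\ave{\sigma}_Q1_Q(x)\Big)^p w(x)\ud x,
\end{equation*}
where \(\sS\) runs over the sparse families in all dyadic systems, and \(R\) over the cubes of the same system with \(\sigma(R)>0\). By the theorems of Lacey, Sawyer and Uriarte-Tuero \cite{LSU} on positive dyadic operators,
\begin{equation*}\begin{split}
  \Norm{A_{\sS}(f\sigma)}{L^{p,\infty}(w)}&\lesssim\Car_{p'}(\sigma,w)^{1/p'}\Norm{f}{L^p(\sigma)},\\
  \Norm{A_{\sS}(f\sigma)}{L^{p}(w)}&\lesssim\big(\Car_p(w,\sigma)^{1/p}+\Car_{p'}(\sigma,w)^{1/p'}\big)\Norm{f}{L^p(\sigma)}.
\end{split}\end{equation*}
Together with sparse domination, this yields:

\begin{theorem}\label{thm:reduction}
Inequality \eqref{eq:weak} holds with \(C\lesssim\Car_{p'}(\sigma,w)^{1/p'}\), and inequality \eqref{eq:strong} holds with \(C\lesssim\Car_p(w,\sigma)^{1/p}+\Car_{p'}(\sigma,w)^{1/p'}\).
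\end{theorem}

All our hypotheses come in pairs which are exchanged by \((w,\sigma,p)\leftrightarrow(\sigma,w,p')\). It is therefore enough to bound \(\Car_p(w,\sigma)\), for arbitrary \(p\), using only the condition that has the bump on \(\sigma\).

\section{The distribution of a weight on nested cubes}\label{sec:levels}

Let \(E_h:=\{2^h\leq\sigma<2^{h+1}\}\) for \(h\in\Z\). For a cube with \(\sigma(Q)>0\), put
\begin{equation*}
  s_Q:=\ave{\sigma}_Q,\qquad k(Q):=\lfloor\log_2 s_Q\rfloor,\qquad
  \nu_Q(h):=\frac{\sigma(Q\cap E_h)}{\sigma(Q)}.
\end{equation*}
We call \(k(Q)\) the \emph{level} of \(Q\), and regard \(\nu_Q\) as a probability measure on \(\Z\). For \(Q\subseteq P\) and \(q>1\), the change of the distribution from \(P\) to \(Q\) is measured by
\begin{equation*}
  \Lambda(Q,P):=\{h\in\Z:\nu_Q(h)>2\nu_P(h)\},\qquad
  D_q(Q,P):=\sum_{h\in\Lambda(Q,P)}\nu_Q(h)^q.
\end{equation*}
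Note that \(D_q(P,P)=0\).

The numbers \(\nu_Q(h)\) form a martingale with respect to the measure \(\sigma\). The next lemma is an instance of the classical method of counting the jumps of a martingale by convexity.

\begin{lemma}\label{lem:jumps}
Let \(\sP\) be a finite family of dyadic subcubes of \(R\). For each \(P\in\sP\), let \(\sG(P)\) be a finite family of pairwise disjoint dyadic subcubes of \(P\) of positive \(\sigma\)-measure. Suppose that no dyadic cube belongs to more than one of the collections
\begin{equation*}
  \sH(P):=\{L\text{ dyadic}: Q\subsetneq L\subseteq P\text{ for some }Q\in\sG(P)\},\qquad P\in\sP.
\end{equation*}
Then, for every \(q>1\),
\begin{equation*}
  \sum_{P\in\sP}\sum_{Q\in\sG(P)}D_q(Q,P)\sigma(Q)\leq C_q\,\sigma(R).
\end{equation*}
\end{lemma}

\begin{proof}
Let \(\Theta(L):=\sigma(L)\sum_h\nu_L(h)^q\), with \(\Theta(L):=0\) if \(\sigma(L)=0\). Then \(0\leq\Theta(L)\leq\sigma(L)\). If a cube \(L\) is partitioned into cubes \(L'\), then
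\begin{equation}\label{eq:martingale}
  \sum_{L'}\sigma(L')\nu_{L'}(h)=\sigma(L)\nu_L(h),
\end{equation}
where cubes of \(\sigma\)-measure zero are omitted. Jensen's inequality therefore gives
\begin{equation*}
  \Delta(L):=\sum_{L'\text{ child of }L}\Theta(L')-\Theta(L)\geq0.
\end{equation*}
The sum of \(\Delta(L)\) over the first \(N\) dyadic generations of \(R\) telescopes and is at most \(\sigma(R)\). Hence
\begin{equation}\label{eq:telescope}
  \sum_{L\subseteq R}\Delta(L)\leq\sigma(R).
\end{equation}

If \(\sH(P)\) is empty, then \(\sG(P)\subseteq\{P\}\), and \(P\) contributes nothing. Otherwise, let \(\sG^+(P)\) consist of those children of members of \(\sH(P)\) which are not themselves in \(\sH(P)\). This is a partition of \(P\), and it contains \(\sG(P)\). By telescoping and \eqref{eq:martingale},
\begin{equation*}
  \sum_{L\in\sH(P)}\Delta(L)=\sum_{Q\in\sG^+(P)}\Theta(Q)-\Theta(P)
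  =\sum_{Q\in\sG^+(P)}\sigma(Q)\sum_h\Phi(\nu_Q(h),\nu_P(h)),
\end{equation*}
where \(\Phi(x,y):=x^q-y^q-qy^{q-1}(x-y)\geq0\). The function \(u\mapsto\Phi(1,u)\) decreases strictly to zero on \([0,1]\). Thus \(\Phi(x,y)\geq c_qx^q\) for \(x>2y\), with \(c_q:=\Phi(1,\frac12)>0\), and so
\begin{equation*}
  \sum_{L\in\sH(P)}\Delta(L)\geq c_q\sum_{Q\in\sG(P)}D_q(Q,P)\sigma(Q).
\end{equation*}
It remains to sum over \(P\) and use \eqref{eq:telescope}.
\end{proof}

We next isolate the property shared by all the bump conditions. A family of cubes of positive \(\sigma\)-measure is called \emph{graded} if any two distinct members with the same level are disjoint.

\begin{definition}
Let \(q>1\) and \(\kappa\in(0,1)\). The pair \((w,\sigma)\) is \emph{\((q,\kappa)\)-stable with constant \(K\)} if there are numbers \(b_P\geq0\), indexed by the cubes of positive \(\sigma\)-measure, with two properties. First,
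\begin{equation}\label{eq:packing}
  \sum_{P\in\sP}b_P\sigma(P)\leq K\sigma(R)
\end{equation}
for every cube \(R\) and every graded sparse family \(\sP\) of dyadic subcubes of \(R\). Second,
\begin{equation}\label{eq:stable}
  \alpha_Q\leq b_P+K\,D_q(Q,P)^{1/\kappa}\qquad\text{if }Q\subseteq P\text{ and }k(Q)=k(P).
\end{equation}
\end{definition}

\section{Stability implies Carleson}\label{sec:main}

\begin{theorem}\label{thm:main}
If \((w,\sigma)\) is \((q,\kappa)\)-stable with constant \(K\), then
\begin{equation*}
  \Car_p(w,\sigma)\leq C_{p,q,\kappa}\,K.
\end{equation*}
\end{theorem}

The proof occupies this section. After multiplying \(w\) by a constant, we may assume that \(K=1\). Taking \(Q=P\) in \eqref{eq:stable}, and \(\sP=\{P\}\), \(R=P\) in \eqref{eq:packing}, we find that
\begin{equation}\label{eq:single}
  \alpha_P\leq b_P\leq1.
\end{equation}
Fix \(R\) and a sparse family \(\sS\) of dyadic subcubes of \(R\). Cubes of \(\sigma\)-measure zero may be discarded.

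Call \(F\in\sS\) \emph{principal} if \(k(F)>k(L)\) for all \(L\in\sS\) with \(L\supsetneq F\). The principal cubes form a graded family. For \(Q\in\sS\), let \(\pi Q\) be the smallest principal cube containing \(Q\). Among the members of \(\sS\) that contain \(Q\), it is the largest one of maximal level; in particular, \(k(Q)\leq k(\pi Q)\). For a principal cube \(F\) and integers \(j,m\geq0\), let
\begin{equation*}
  \sS_j(F):=\{Q\in\sS:\pi Q=F,\ k(Q)=k(F)-j\},
\end{equation*}
and let \(\sS_{j,m}(F)\) consist of the members of \(\sS_j(F)\) which are strictly contained in exactly \(m\) others. The families \(\sS_{j,m}:=\bigcup_F\sS_{j,m}(F)\) partition \(\sS\).

The cubes of \(\sS_{j,m}(F)\) are pairwise disjoint. If two cubes of \(\sS_{j,m}\) intersect and have the same level, then their principal cubes intersect and have the same level, so they coincide. Hence \(\sS_{j,m}\) is graded. Summing a geometric series, we get the pointwise bound
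\begin{equation*}
  \sum_{Q\in\sS_{j,m}}s_Q1_Q\leq4\max_{Q\in\sS_{j,m}}s_Q1_Q.
\end{equation*}
By Minkowski's inequality,
\begin{equation}\label{eq:split}
  \BNorm{\sum_{Q\in\sS}s_Q1_Q}{L^p(w)}\leq4\sum_{j,m\geq0}W_{j,m}^{1/p},
\end{equation}
where
\begin{equation*}
  W_{j,m}:=\sum_{Q\in\sS_{j,m}}s_Q^pw(Q)=\sum_{Q\in\sS_{j,m}}\alpha_Q\sigma(Q).
\end{equation*}
We show that these numbers decay exponentially in each index.

\begin{lemma}\label{lem:j}
\(W_{j,m}\leq2^{(1-j)p}\sigma(R)\).
\end{lemma}

\begin{proof}
The cubes \(Q\in\sS_{j,m}(F)\) are disjoint subsets of \(F\) with \(s_Q\leq2^{1-j}s_F\). Therefore
\begin{equation*}
  W_{j,m}\leq2^{(1-j)p}\sum_F s_F^pw(F)=2^{(1-j)p}\sum_F\alpha_F\sigma(F).
\end{equation*}
The last sum is at most \(\sigma(R)\) by \eqref{eq:single} and \eqref{eq:packing}.
\end{proof}

\begin{lemma}\label{lem:m}
\(W_{j,m}\leq C_{p,q}\,2^{-(1-\kappa)m/2}\sigma(R)\).
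\end{lemma}

\begin{proof}
The averages of \(\sigma\) over any two cubes of \(\sS_j(F)\) differ by a factor of at most two. Together with sparseness, this gives
\begin{equation}\label{eq:decay}
  \sum_{L'\in\sS_{j,i+\ell}(F),\ L'\subseteq L}\sigma(L')
  \leq2s_L\cdot2^{-\ell}\abs{L}=2^{1-\ell}\sigma(L)
\end{equation}
for all \(i,\ell\geq0\) and \(L\in\sS_{j,i}(F)\).

We first pass to the middle generation \(n:=\lfloor m/2\rfloor\). Every \(Q'\in\sS_{j,m}(F)\) lies in a unique \(Q\in\sS_{j,n}(F)\). The contribution to \(W_{j,m}\) of the cubes \(Q'\) in a given \(Q\) can be bounded in two ways. By disjointness,
\begin{equation*}
  \sum_{Q'}s_{Q'}^pw(Q')\leq2^ps_Q^pw(Q)=2^p\alpha_Q\sigma(Q).
\end{equation*}
By \eqref{eq:single}, \eqref{eq:decay} and \(m-n\geq n\), the same sum satisfies
\begin{equation*}
  \sum_{Q'}\alpha_{Q'}\sigma(Q')\leq\sum_{Q'}\sigma(Q')\leq2^{1-n}\sigma(Q).
\end{equation*}
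Consequently,
\begin{equation}\label{eq:middle}
  W_{j,m}\leq2^p\sum_{Q\in\sS_{j,n}}\min(\alpha_Q,2^{-n})\,\sigma(Q).
\end{equation}

Next we compare the middle generation with the top one. For \(P\in\sS_{j,0}(F)\), let \(\sG(P):=\{Q\in\sS_{j,n}(F):Q\subseteq P\}\). These families partition \(\sS_{j,n}\). If \(Q\in\sG(P)\), then \(k(Q)=k(P)\). Thus \eqref{eq:stable} and the inequality \(\min(x+y,z)\leq x+y^{\kappa}z^{1-\kappa}\) show that
\begin{equation}\label{eq:twoTerms}
  \min(\alpha_Q,2^{-n})\leq b_P+2^{-(1-\kappa)n}D_q(Q,P).
\end{equation}
For the first term, \eqref{eq:decay} and \eqref{eq:packing}, applied to the graded family \(\sS_{j,0}\), give
\begin{equation*}
  \sum_{P\in\sS_{j,0}}b_P\sum_{Q\in\sG(P)}\sigma(Q)
  \leq2^{1-n}\sum_{P\in\sS_{j,0}}b_P\sigma(P)\leq2^{1-n}\sigma(R).
\end{equation*}

For the second term, we check that Lemma~\ref{lem:jumps} applies with \(\sP=\sS_{j,0}\). Suppose that \(Q\subsetneq L\subseteq P\), where \(P\in\sS_{j,0}(F)\) and \(Q\in\sG(P)\). Any principal cube containing \(L\) contains \(Q\), and hence contains \(\pi Q=F\). So \(F\) is the smallest principal cube containing \(L\), and is determined by \(L\). Since the cubes of \(\sS_{j,0}(F)\) are disjoint, \(P\) is also determined by \(L\). The lemma now gives
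\begin{equation*}
  \sum_{P\in\sS_{j,0}}\sum_{Q\in\sG(P)}D_q(Q,P)\sigma(Q)\leq C_q\sigma(R).
\end{equation*}
Inserting \eqref{eq:twoTerms} into \eqref{eq:middle}, we obtain
\begin{equation*}
  W_{j,m}\leq2^p\big(2^{1-n}+C_q2^{-(1-\kappa)n}\big)\sigma(R),
\end{equation*}
which proves the lemma.
\end{proof}

The geometric mean of the bounds in Lemmas~\ref{lem:j} and~\ref{lem:m} is
\begin{equation*}
  W_{j,m}\lesssim2^{-jp/2}\,2^{-(1-\kappa)m/4}\sigma(R).
\end{equation*}
Since \(\kappa<1\), the right side of \eqref{eq:split} is at most a constant multiple of \(\sigma(R)^{1/p}\). This proves Theorem~\ref{thm:main}.

\section{Bumps imply stability}\label{sec:bumps}

\subsection*{The scale of gauge conditions}
The positive part of Theorem~\ref{thm:scale} follows from Theorems~\ref{thm:reduction} and~\ref{thm:main} and the next lemma.

\begin{lemma}\label{lem:scale}
Let \(\tau\in(0,1)\), and fix \(1<q<\min\{1/\tau,1/(1-\tau)\}\). If \eqref{eq:scale} holds, then \((w,\sigma)\) is \((q,q\tau)\)-stable with constant \(2\cdot3^{1/\tau}\|a\|\).
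\end{lemma}

\begin{proof}
Let \(c_i\) be the supremum of \(a\) over \([2^{i-1},2^{i+1})\), so that \(\sum_ic_i\leq2\|a\|\). Define
\begin{equation*}
  \beta_P:=\sum_hc_{h-k(P)}\nu_P(h).
\end{equation*}
If \(\sP\) is a graded family of subcubes of \(R\), then
\begin{equation}\label{eq:betaPacking}\begin{split}
  \sum_{P\in\sP}\beta_P\sigma(P)
  &=\sum_{h,k}c_{h-k}\sum_{P\in\sP,\ k(P)=k}\sigma(P\cap E_h)\\
  &\leq\sum_{h,k}c_{h-k}\,\sigma(R\cap E_h)\leq2\|a\|\sigma(R).
\end{split}\end{equation}

Let \(Q\subseteq P\) have the same level \(k\), and write \(\Lambda=\Lambda(Q,P)\). On \(E_h\) we have \(a(\sigma/s_Q)\leq c_{h-k}\), so \eqref{eq:scale} implies
\begin{equation}\label{eq:discrete}
  \alpha_Q^{\tau}\leq\sum_hc_{h-k}^{\tau}\nu_Q(h).
\end{equation}
By the definition of \(\Lambda\) and Jensen's inequality,
\begin{equation*}
  \sum_{h\notin\Lambda}c_{h-k}^{\tau}\nu_Q(h)\leq2\sum_hc_{h-k}^{\tau}\nu_P(h)\leq2\beta_P^{\tau}.
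\end{equation*}
By H\"older's inequality and \(q<1/(1-\tau)\),
\begin{equation*}
  \sum_{h\in\Lambda}c_{h-k}^{\tau}\nu_Q(h)
  \leq(2\|a\|)^{\tau}\Big(\sum_{h\in\Lambda}\nu_Q(h)^{1/(1-\tau)}\Big)^{1-\tau}
  \leq(2\|a\|)^{\tau}D_q(Q,P)^{1/q}.
\end{equation*}
Hence \(\alpha_Q\leq3^{1/\tau}\big(\beta_P+2\|a\|D_q(Q,P)^{1/(q\tau)}\big)\), and we may take \(b_P=3^{1/\tau}\beta_P\).
\end{proof}

\subsection*{Orlicz and entropy bumps}
For a given cube \(Q\), write \(t(x):=\sigma(x)/s_Q\). Suppose that, for each \(Q\), the inequality \(\alpha_Q\leq a(t(x))\) holds on a subset of \(Q\) of \(\sigma\)-measure at least \(\sigma(Q)/2\). Then clearly
\begin{equation}\label{eq:median}
  [w,\sigma]_{p,\tau}\leq2^{1/\tau}\|a\|\qquad\text{for all }\tau\in(0,1].
\end{equation}
In checking this hypothesis we may assume that \(\alpha_Q>0\). We shall use that the set \(\{x\in Q:t(x)<1/4\}\) has \(\sigma\)-measure at most \(\sigma(Q)/4\).

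By Fubini's theorem, \(\bar B\in B_p\) is equivalent to \(\int_1^{\infty}\bar B^{-1}(t)^{-p}\ud t<\infty\). Since \(t\leq B^{-1}(t)\bar B^{-1}(t)\leq2t\), it is also equivalent to
\begin{equation}\label{eq:Bp}
  \int_1^{\infty}\Big(\frac{B^{-1}(t)}{t}\Big)^p\ud t<\infty.
\end{equation}

\begin{lemma}\label{lem:Orlicz}
If \(\bar B\in B_p\) and \eqref{eq:bumpB} holds, then \([w,\sigma]_{p,\tau}<\infty\) for all \(\tau\in(0,1]\).
\end{lemma}

\begin{proof}
We may assume that the supremum in \eqref{eq:bumpB} is at most one. Let \(\lambda:=\Norm{\sigma^{1/p'}}{B,Q}\), so that \(\ave{w}_Q\lambda^p\leq1\). The part of \(Q\) where \(B(\sigma^{1/p'}/\lambda)>4t\) has \(\sigma\)-measure at most
\begin{equation*}
  \frac{s_Q}{4}\int_QB(\sigma^{1/p'}/\lambda)\ud x\leq\frac{\sigma(Q)}{4}.
\end{equation*}
Thus both \(t\geq1/4\) and \(\sigma^{1/p'}\leq\lambda B^{-1}(4t)\) hold on a set of \(\sigma\)-measure at least \(\sigma(Q)/2\). On this set,
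\begin{equation*}
  \alpha_Q=\ave{w}_Q\,\sigma^{p-1}t^{1-p}\leq a(t),\qquad
  a(t):=B^{-1}(4t)^p\,t^{1-p}\,1_{[1/4,\infty)}(t).
\end{equation*}
For \(j\geq-2\), the supremum of \(a\) over \([2^j,2^{j+1})\) is at most a constant times the integral of \((B^{-1}(t)/t)^p\) over \([2^{j+3},2^{j+4}]\). So \(a\) is a gauge by \eqref{eq:Bp}, and \eqref{eq:median} applies.
\end{proof}

The positive part of Theorem~\ref{thm:Orlicz} now follows from that of Theorem~\ref{thm:scale}.

\begin{proof}[Proof of Corollary~\ref{cor:entropy}]
Put \(\Psi(u):=u\varepsilon(u)\), and assume that \(\alpha_Q\Psi(\rho_{\sigma}(Q))\leq1\). We have \(\rho_{\sigma}(Q)\geq1\), and Stein's \(L\log L\) inequality gives
\begin{equation*}
  \frac{1}{\sigma(Q)}\int_Q\log(e+t(x))\,\sigma(x)\ud x\leq c_d\,\rho_{\sigma}(Q).
\end{equation*}
By Chebyshev's inequality, \(\log(e+t)\leq4c_d\rho_{\sigma}(Q)\) outside a set of \(\sigma\)-measure at most \(\sigma(Q)/4\). Hence \eqref{eq:median} applies with
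\begin{equation*}
  a(t):=\frac{1_{[1/4,\infty)}(t)}{\Psi\big(\max\{1,(4c_d)^{-1}\log(e+t)\}\big)}.
\end{equation*}
This is a gauge, because \(1/\Psi\) is decreasing and integrable on \([1,\infty)\).
\end{proof}

\subsection*{Rearrangement invariant bumps}
We use two standard facts from \cite{BS}. The first is H\"older's inequality \(\ave{\abs{fg}}_Q\leq\Norm{f}{Y,Q}\Norm{g}{Y',Q}\). The second is that the dilation \(\phi\mapsto\phi(\cdot/c)\), \(c\geq1\), has norm at most \(c\) on \(Y'\). Write \(\mu:=\Norm{M_{Y'}}{L^p\to L^p}\).

\begin{lemma}\label{lem:weakLp}
The function \(u\mapsto u^{-1/p}\) satisfies \(\Norm{u^{-1/p}}{Y'}^p\leq2\mu^p\).
\end{lemma}

\begin{proof}
Let \(Q_x\) be the smallest closed cube which is centred at the origin and contains \(x\), and let \(v(x):=\abs{Q_x}\). The map \(v\) takes Lebesgue measure on \(\R^d\) to Lebesgue measure on \((0,\infty)\). For \(N>1\), let \(f:=\min(1,v^{-1/p})1_{\{v\leq N^2\}}\), so that \(\Norm{f}{p}^p=1+2\log N\). If \(N\leq v(x)\leq N^2\), then
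\begin{equation*}
  f^*_{Q_x}(u)=v(x)^{-1/p}\min(v(x),1/u)^{1/p}\geq v(x)^{-1/p}\min(N,1/u)^{1/p}.
\end{equation*}
Integration of \((M_{Y'}f)^p\) over these \(x\) shows that
\begin{equation*}
  \Norm{\min(N,1/u)^{1/p}}{Y'}^p\log N\leq\mu^p(1+2\log N).
\end{equation*}
Divide by \(\log N\), let \(N\to\infty\), and use the Fatou property of \(Y'\).
\end{proof}

\begin{lemma}
The pair \((w,\sigma)\) is \((\frac32,\frac34)\)-stable with constant \(C_pN_Y^p\).
\end{lemma}

\begin{proof}
By homogeneity, we may assume that \(\sup_Q\ave{w}_Q^{1/p}\Norm{\sigma^{1/p'}}{Y,Q}=1\), so that \(N_Y=\mu\). Let \(\gamma_P:=\Norm{\sigma^{1/p}}{Y',P}^p/s_P\). The cubes \(P\) of a sparse family \(\sP\) in \(R\) contain disjoint sets of measure at least \(\abs{P}/2\). Therefore
\begin{equation*}
  \sum_{P\in\sP}\gamma_P\sigma(P)=\sum_{P\in\sP}\Norm{\sigma^{1/p}}{Y',P}^p\abs{P}
  \leq2\int M_{Y'}(1_R\sigma^{1/p})^p\ud x\leq2\mu^p\sigma(R).
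\end{equation*}

For \(\Gamma\subseteq\Z\), let \(\sigma_{\Gamma}:=\sum_{h\in\Gamma}2^h1_{E_h}\). H\"older's inequality gives
\begin{equation*}
  \nu_Q(\Gamma)s_Q\leq2^{1/p}\ave{\sigma^{1/p'}\sigma_{\Gamma}^{1/p}}_Q
  \leq2^{1/p}\Norm{\sigma^{1/p'}}{Y,Q}\Norm{\sigma_{\Gamma}^{1/p}}{Y',Q}.
\end{equation*}
Raising this to the power \(p\) and multiplying by \(\ave{w}_Q/s_Q\), we get
\begin{equation}\label{eq:Gamma}
  \nu_Q(\Gamma)^p\,\alpha_Q\leq\frac{2}{s_Q}\Norm{\sigma_{\Gamma}^{1/p}}{Y',Q}^p.
\end{equation}
Now let \(Q\subseteq P\) have the same level, and write \(\Lambda=\Lambda(Q,P)\).

Suppose first that \(\nu_Q(\Lambda)\leq1/2\), and take \(\Gamma:=\Z\setminus\Lambda\). For \(h\in\Gamma\),
\begin{equation*}
  \frac{\abs{Q\cap E_h}}{\abs{Q}}\leq2^{-h}s_Q\nu_Q(h)\leq4\cdot2^{-h}s_P\nu_P(h)\leq8\frac{\abs{P\cap E_h}}{\abs{P}}.
\end{equation*}
Thus \((\sigma_{\Gamma})_Q^*(u)\leq\sigma_P^*(u/8)\), and so \(\Norm{\sigma_{\Gamma}^{1/p}}{Y',Q}\leq8\Norm{\sigma^{1/p}}{Y',P}\). By \eqref{eq:Gamma}, \(\alpha_Q\leq C_p\gamma_P\).

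Suppose next that \(\nu_Q(\Lambda)>1/2\). Put \(D:=D_2(Q,P)>0\) and take \(\Gamma:=\{h\in\Lambda:\nu_Q(h)\leq4D\}\). Then \(\nu_Q(\Lambda\setminus\Gamma)\leq D/(4D)\), so \(\nu_Q(\Gamma)\geq1/4\). For every \(\lambda>0\),
\begin{equation*}
  \frac{\abs{Q\cap\{\sigma_{\Gamma}>\lambda\}}}{\abs{Q}}
  \leq\sum_{h\in\Gamma,\ 2^h>\lambda}2^{-h}s_Q\nu_Q(h)\leq\frac{8s_QD}{\lambda}.
\end{equation*}
Thus \((\sigma_{\Gamma})_Q^*(u)\leq8s_QD/u\). By Lemma~\ref{lem:weakLp} and \eqref{eq:Gamma},
\begin{equation*}
  \alpha_Q\leq C_p\mu^pD_2(Q,P)\leq C_p\mu^pD_{3/2}(Q,P)^{4/3}.
\end{equation*}
In both cases \eqref{eq:stable} holds with \(b_P=C_p\gamma_P\).
\end{proof}

In view of Theorems~\ref{thm:reduction} and~\ref{thm:main}, this proves Theorem~\ref{thm:ri}.

\subsection*{Wavelet expansions}
We turn to Corollary~\ref{cor:wavelet}. Each of the sufficient conditions implies that \(\sup_Q\alpha_Q<\infty\), by \eqref{eq:single}. Since \(w\not\equiv0\), this gives \(\sigma([-N,N])\lesssim N^{p'}\) for large \(N\). Hence \(\psi_J\in L^{p'}(\sigma)\), and \(g\mapsto\pair{\psi_J}{g}\) is continuous on \(L^p(\sigma^{1-p};X)\).

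For finitely supported sequences with \(\abs{\theta_J}\leq1\), the operators
\begin{equation*}
  g\mapsto\sum_J\theta_J\pair{\psi_J}{g}\psi_J
\end{equation*}
are Calder\'on--Zygmund operators with uniform constants \cite[Section~3]{HSV}. By \eqref{eq:strong} with \(g=f\sigma\), they are uniformly bounded from \(L^p(\sigma^{1-p};X)\) to \(L^p(w;X)\). So is the identity, which is a Calder\'on--Zygmund operator with kernel zero. The space \(L^p(w;X)\) is reflexive and contains no copy of \(c_0\). By the Bessaga--Pe{\l}czy\'nski theorem, the wavelet series of \(g\) converges unconditionally in it, and the sum \(Ug\) depends boundedly on \(g\).

If \(g\) is bounded and compactly supported, the series also converges to \(g\) in \(L^2(\R;X)\), because the partial sum operators are uniformly bounded there and \(L^2(\R)\otimes X\) is dense. Passing to almost everywhere convergent subsequences, we see that \(Ug=g\) in \(L^p(w;X)\). Such functions are dense in \(L^p(\sigma^{1-p};X)\), so the corollary follows.

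\section{Sharpness}\label{sec:sharp}

In this section \(d=1\), the functions are scalar, and \(H\) is the Hilbert transform.

\subsection*{The class of Young functions}
Suppose that \(\bar B\notin B_p\). Let
\begin{equation*}
  \sigma:=1_{[-1,0]},\qquad w(x):=\min\{B^{-1}(x),x^{1/p'}\}^p\,1_{(1,\infty)}(x).
\end{equation*}
If an interval \(I\) meets both supports, then \(w^{1/p}\leq\min\{B^{-1}(\abs{I}),\abs{I}^{1/p'}\}\) on \(I\), while
\begin{equation*}
  \Norm{\sigma^{1/p'}}{B,I}\leq\frac{1}{B^{-1}(\abs{I})},\qquad
  \ave{\sigma}_I^{1/p'}\leq\abs{I}^{-1/p'}.
\end{equation*}
So \eqref{eq:bumpB} holds, and \eqref{eq:bumpA} holds for every \(A\). On the other hand, \(H\sigma(x)\gtrsim1/x\) for \(x>1\), so
\begin{equation*}
  \int\abs{H\sigma}^pw\ud x\gtrsim\int_1^{\infty}\min\{B^{-1}(x)^px^{1-p},1\}\frac{\ud x}{x}.
\end{equation*}
The function \(B^{-1}(x)^px^{1-p}\) varies by a bounded factor on each interval \([2^j,2^{j+1}]\). Since \eqref{eq:Bp} fails, the last integral diverges, and \eqref{eq:strong} fails for \(f=1_{[-1,0]}\). The case \(\bar A\notin B_{p'}\) follows by duality. This completes the proof of Theorem~\ref{thm:Orlicz}.

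\subsection*{The endpoint of the scale}
We first justify the remark that \([w,\sigma]_{p,1}<\infty\) suffices for \(M\). For each \(k\), take the maximal dyadic subcubes of \(R\) of level \(k\). Together they form a graded family \(\sP\). The estimates \eqref{eq:betaPacking} and \eqref{eq:discrete} remain valid for \(\tau=1\), and they give
\begin{equation*}
  \int_R\sup_{Q\subseteq R}(s_Q1_Q)^pw\ud x\leq2^p\sum_{P\in\sP}\alpha_P\sigma(P)\leq2^{p+1}\|a\|\sigma(R),
\end{equation*}
with the supremum over dyadic cubes. This is Sawyer's testing condition \cite{Sawyer} for the maximal operator of any dyadic system, and finitely many such operators dominate \(M\).

For the Hilbert transform we use the construction of Reguera and Thiele \cite{RT}; see also \cite{RS}. It provides an absolute constant \(C_0\) and, for every integer \(N\geq1\), a weight \(u_N\) supported in \([0,1]\) and a set \(G_N\subseteq[0,1]\) such that
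\begin{equation*}
  u_N([0,1])=1,\qquad u_N(G_N)\geq\tfrac13,
\end{equation*}
\begin{equation*}
  Mu_N\leq C_0u_N\quad\text{and}\quad\abs{Hu_N}\geq Nu_N\quad\text{on }G_N.
\end{equation*}
Define
\begin{equation*}
  \sigma:=\sum_{N\geq1}u_N(\cdot-3N),\qquad G:=\bigcup_{N\geq1}(G_N+3N),\qquad w:=\sigma^{1-p}1_G.
\end{equation*}
An interval which meets \(i\geq2\) of the blocks \([3N,3N+1]\) has length at least \(3i-4\geq i\), so the average of \(\sigma\) over it is at most one. Since \(Mu_N\geq1\) on \([0,1]\), it follows that \(1\leq M\sigma\leq C_0\sigma\) on \(G\). In particular, \(w\) is bounded.

For every interval \(I\) with \(\sigma(I)>0\), we have \(\sigma/s_I\geq1/C_0\) on \(I\cap G\), and
\begin{equation*}
  \alpha_I=\frac{1}{\sigma(I)}\int_{I\cap G}\Big(\frac{\sigma}{s_I}\Big)^{-p}\sigma\ud x.
\end{equation*}
So \eqref{eq:scale} holds with \(\tau=1\) and the gauge \(a(t)=t^{-p}1_{[1/C_0,\infty)}(t)\). Moreover, \(ws_I^{p-1}\leq C_0^{p-1}\) on \(I\). Hence \eqref{eq:bumpA} holds for every Young function \(A\), and \([\sigma,w]_{p',1}<\infty\) by Lemma~\ref{lem:Orlicz}. Nevertheless, \(f_N:=1_{[3N,3N+1]}\) has norm one in \(L^p(\sigma)\), while
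\begin{equation*}
  \int\abs{H(f_N\sigma)}^pw\ud x\geq\int_{G_N}\abs{Hu_N}^pu_N^{1-p}\ud x\geq\frac{N^p}{3}.
\end{equation*}
Thus \eqref{eq:strong} fails, and the proof of Theorem~\ref{thm:scale} is complete.

\begin{thebibliography}{99}

\bibitem{BS} C.~Bennett and R.~Sharpley, \emph{Interpolation of operators}, Academic Press, 1988.

\bibitem{CR} J.~M. Conde-Alonso and G.~Rey, \emph{A pointwise estimate for positive dyadic shifts and some applications}, Math. Ann. \textbf{365} (2016).

\bibitem{CMP} D.~Cruz-Uribe, J.~M. Martell and C.~P\'erez, \emph{Weights, extrapolation and the theory of Rubio de Francia}, Birkh\"auser, 2011.

\bibitem{CP} D.~Cruz-Uribe and C.~P\'erez, \emph{Sharp two-weight, weak-type norm inequalities for singular integral operators}, Math. Res. Lett. \textbf{6} (1999).

\bibitem{CRV} D.~Cruz-Uribe, A.~Reznikov and A.~Volberg, \emph{Logarithmic bump conditions and the two-weight boundedness of Calder\'on--Zygmund operators}, Adv. Math. \textbf{255} (2014).

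\bibitem{DLR} C.~Domingo-Salazar, M.~Lacey and G.~Rey, \emph{Borderline weak-type estimates for singular integrals and square functions}, Bull. Lond. Math. Soc. \textbf{48} (2016).

\bibitem{Figiel} T.~Figiel, \emph{Singular integral operators: a martingale approach}, in: Geometry of Banach spaces (Strobl, 1989), Cambridge Univ. Press, 1990.

\bibitem{HL} T.~Hyt\"onen and M.~Lacey, \emph{The \(A_p\)--\(A_\infty\) inequality for general Calder\'on--Zygmund operators}, Indiana Univ. Math. J. \textbf{61} (2012).

\bibitem{HNVW} T.~Hyt\"onen, J.~van Neerven, M.~Veraar and L.~Weis, \emph{Analysis in Banach spaces, Volume III}, Springer, 2023.

\bibitem{HSV} T.~Hyt\"onen, O.~Salinas and B.~Viviani, \emph{Wavelet expansions for weighted, vector-valued BMO functions}, J. Anal. Math. \textbf{111} (2010).

\bibitem{Lacey} M.~Lacey, \emph{On the separated bumps conjecture for Calder\'on--Zygmund operators}, Hokkaido Math. J. \textbf{45} (2016).

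\bibitem{LSU} M.~Lacey, E.~Sawyer and I.~Uriarte-Tuero, \emph{Two weight inequalities for discrete positive operators}, arXiv:0911.3437.

\bibitem{LS} M.~Lacey and S.~Spencer, \emph{On entropy bumps for Calder\'on--Zygmund operators}, Concr. Oper. \textbf{2} (2015).

\bibitem{Lerner13} A.~K. Lerner, \emph{On an estimate of Calder\'on--Zygmund operators by dyadic positive operators}, J. Anal. Math. \textbf{121} (2013).

\bibitem{Lerner22} A.~K. Lerner, \emph{On separated bump conditions for Calder\'on--Zygmund operators}, Proc. Amer. Math. Soc. \textbf{150} (2022).

\bibitem{LN} A.~K. Lerner and F.~Nazarov, \emph{Intuitive dyadic calculus: the basics}, Expo. Math. \textbf{37} (2019).

\bibitem{Li} K.~Li, \emph{Two weight inequalities for bilinear forms}, Collect. Math. \textbf{68} (2017).

\bibitem{Lorist} E.~Lorist, \emph{On pointwise \(\ell^r\)-sparse domination in a space of homogeneous type}, J. Geom. Anal. \textbf{31} (2021).

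\bibitem{NRTV} F.~Nazarov, A.~Reznikov, S.~Treil and A.~Volberg, \emph{A Bellman function proof of the \(L^2\) bump conjecture}, J. Anal. Math. \textbf{121} (2013).

\bibitem{Perez} C.~P\'erez, \emph{On sufficient conditions for the boundedness of the Hardy--Littlewood maximal operator between weighted \(L^p\)-spaces with different weights}, Proc. London Math. Soc. \textbf{71} (1995).

\bibitem{RS} M.~C. Reguera and J.~Scurry, \emph{On joint estimates for maximal functions and singular integrals on weighted spaces}, Proc. Amer. Math. Soc. \textbf{141} (2013).

\bibitem{RT} M.~C. Reguera and C.~Thiele, \emph{The Hilbert transform does not map \(L^1(Mw)\) to \(L^{1,\infty}(w)\)}, Math. Res. Lett. \textbf{19} (2012).

\bibitem{Sawyer} E.~Sawyer, \emph{A characterization of a two-weight norm inequality for maximal operators}, Studia Math. \textbf{75} (1982).

\bibitem{TV} S.~Treil and A.~Volberg, \emph{Entropy conditions in two weight inequalities for singular integral operators}, Adv. Math. \textbf{301} (2016).

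\bibitem{Zhou} Y.~Zhou, \emph{The separated Orlicz bump theorem in \(L^2\)}, arXiv:2610.35949 (2026).

\end{thebibliography}

\end{document}
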